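\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28truemm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Absence of energy cascade and uniform bounds on longitudinal Sobolev norms for the cubic NLS on $\R\times\T$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

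\begin{abstract}
We prove two estimates, uniform in time, for the defocusing cubic nonlinear Schr\"odinger equation on $\R\times\T$. The data need not be small or spatially localized. First, no finite energy solution sends any part of its energy to infinite frequency. Second, derivatives of every order in the Euclidean direction stay bounded in $L^2$. The proofs combine frequency localized interaction Morawetz estimates, bilinear estimates for the tensor square of the solution, and the integrability of the equation in the periodic variable.
\end{abstract}

{\it $2020$ Mathematics Subject Classification Numbers.} 35Q55, 35B40, 42B37.

\section{Introduction}

Let $\T=\R/2\pi\Z$ and $\Sigma=\R\times\T$, with variable $z=(x,y)$. We study the problem
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=|u|^2u,\qquad u(0)=u_0\in H^1(\Sigma).
\end{equation}
It is globally well-posed in $H^s$ for $s\ge1$, see \cite{TT,DY,T}. The mass $\int|u|^2$ and the energy $\int(\frac12|\nabla u|^2+\frac14|u|^4)$ are conserved, so that
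$$E:=\sup_{t\in\R}\|u(t)\|_{H^1}<\infty .$$
These laws do not say at which frequencies the energy is found. The question of weak turbulence is whether it can move to higher and higher frequencies.

On $\R^2$ it cannot, because all solutions scatter \cite{D}. On $\T^2$, Bourgain \cite{B} bounded the $H^s$ norms by powers of $t$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT3} found arbitrarily small solutions whose $H^s$ norm becomes arbitrarily large, by moving most of the kinetic energy to frequencies larger by an arbitrary factor. Unbounded orbits were recently constructed by Chen \cite{C}.

Product spaces lie in between. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} proved modified scattering on $\R\times\T^d$, $1\le d\le4$, for data that are small, smooth and localized in $x$; see also \cite{L}. Their solutions have bounded Sobolev norms if $d=1$, and may be unbounded if $d\ge2$. For general data on $\R\times\T$, the estimates above the energy level depend on time. Deng and Yang \cite{DY} obtained $\|u(t)\|_{H^s}\lesssim\la t\ra^{2(s-1)+}$, and Takaoka \cite{T} lowered the exponent to $\frac{s-1}2+$. He asked whether growing solutions exist, and whether the phenomenon of \cite{CKSTT3} can occur.

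Our first theorem excludes an energy cascade for all finite energy solutions.

\begin{theorem}\label{thm1}
Let $\|u_0\|_{H^1}\le R$. The solution to \eqref{NLS} satisfies
\begin{equation}\label{tight}
\lim_{N\to\infty}\ \sup_{t\in\R}\int_{|\zeta|>N}|\zeta|^2|\widehat u(t,\zeta)|^2\,(d\zeta)=0 .
\end{equation}
Moreover, for all $N\ge1$ and $t\in\R$,
\begin{equation}\label{small}
\int_{|\zeta|>N}|\zeta|^2|\widehat u(t)|^2(d\zeta)\le C(R)\Big(\int\min\Big\{1,\frac{|\zeta|^2}{N^2}\Big\}|\zeta|^2|\widehat{u_0}|^2(d\zeta)+\|u_0\|_{H^1}^4\Big).
\end{equation}
\end{theorem}

By \eqref{small}, a low frequency solution of size $\varepsilon$ never transfers more than $O(\varepsilon^4)$ of energy to much higher frequencies. So the energy transfer of \cite{CKSTT3} is impossible on $\R\times\T$.

In the Euclidean direction we remove the growth in time at every order.

\begin{theorem}\label{thm2}
Let $s\ge1$, $\|u_0\|_{H^1}\le R$ and $\la\partial_x\ra^su_0\in L^2$. Then
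$$\sup_{t\in\R}\|\la\partial_x\ra^su(t)\|_{L^2}\le C(s,R)\big(\|\la\partial_x\ra^su_0\|_{L^2}+\|u_0\|_{H^1}\big).$$
\end{theorem}

\begin{corollary}\label{cor}
Let $u_0\in H^1$, and let $t\to+\infty$ or $t\to-\infty$.

{\rm(i)} The masses $\int|\widehat u(t,\xi,\eta)|^2d\xi$ of the periodic modes converge in $\ell^1(\Z;\la\eta\ra^2)$. Also $\int m(\xi)|\widehat u(t)|^2(d\zeta)$ converges for every continuous $m=O(\la\xi\ra^2)$.

{\rm(ii)} If $u_0\in H^s$ for some $s>1$, then $u$ is bounded on $\R\times\Sigma$ and $\|u(t)\|_{L^\infty}\to0$.
\end{corollary}

\begin{remark}
We do not obtain a uniform bound on $\|\la\partial_y\ra^su(t)\|_{L^2}$ for $s>1$, so the question of growing solutions in \cite{T} is not completely settled. Our theorems show that such a solution could grow only in the periodic direction, and only through a vanishing fraction of its energy. The obstacle is that the modes $|\eta|>N$ exchange longitudinal momentum with the other modes. For this reason we can localize the Morawetz estimate in $\xi$, but not in $\eta$.
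\end{remark}

The idea is to bound the flux in frequency by quantities that are integrable over the whole time axis, rather than small on unit intervals. We start from the interaction Morawetz estimate of \cite{CKSTT1} in the one dimensional form of \cite{PV,CGT}; it was used on product spaces in \cite{TV}. We localize it in frequency by means of densities with quartic corrections. This method is due to Ifrim and Tataru \cite{IT}, who treated small scalar solutions on $\R$, and the corrections go back to the $I$-method \cite{CKSTT2}.

Two further steps are needed on the cylinder. The Morawetz estimate controls $u(x,y)u(x,y')$ only in the mean over $(y,y')$, whereas the flux involves $y=y'$. We recover this trace, globally in time, from the equation for $u\otimes u$; trace estimates of this kind appear in \cite{KM}. Next, a normal form for weights in $\eta$ produces sextic terms that the Morawetz estimate does not control. We avoid them with the Zakharov--Shabat invariants in $y$ at a large spectral parameter, in the spirit of \cite{KVZ}.

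Section \ref{s2} fixes the notation. Section \ref{s3} contains the bilinear estimates, and Section \ref{s4} the modified densities. The localized Morawetz estimates are proved in Section \ref{s5}, and the main results in Section \ref{s6}.

\section{Notation}\label{s2}

We write $\zeta=(\xi,\eta)\in\R\times\Z$, and $(d\zeta)$ is the product of the Lebesgue and counting measures. The Fourier transform is unitary. We put $\tau_hv=v(\cdot+h)$, and $\la h\ra$ always refers to the $x$-components of $h$. The Hardy--Littlewood maximal operator in $x$, applied twice, is denoted by $\cM$.

The letters $K,L,N$ denote powers of two, except in Theorem \ref{thm1}. Fix an even smooth $\phi$ with $0\le\phi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\psi=\phi-\phi(2\,\cdot)$. For $K\ge1$ let $P_{\le K}=\phi(D_x/K)$ and $P_{>K}=1-P_{\le K}$. For $K<1$ we set $P_{\le K}=0$, $P_{>K}=1$, and identify $K$ with $0$.

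Given $L$, put $\ell(L)=L+L^{-1}$ and $\lambda=c_0L$, where $c_0\le2^{-10}$ is a small absolute power of two. Fix a smooth real $\varphi$ supported in $[-1,1]$ with $\sum_j\varphi(\cdot-j)=1$. The windows at scale $L$ are
$$v_j=\varphi_j(D_x)v,\qquad\varphi_j(\xi)=\varphi(\xi/\lambda-j).$$
We also use the wider projection $Q_j=\phi((D_x-j\lambda)/8\lambda)$.

For a function $\gamma$ of several frequencies $\zeta_\nu$, set
$$\|\gamma\|=\inf\Big\{\int\la h\ra^8d|\mu|(h)\ :\ \gamma=\int e^{i\sum h_\nu\cdot\zeta_\nu}d\mu(h)\Big\}.$$
Thus a multilinear form with symbol $\gamma$ is an average of products of translates. We write $\gamma=O_*(\varepsilon)$ if $\|\gamma\|\lesssim\varepsilon$. The norm is submultiplicative up to a constant. A Schwartz function of linear forms in the $\xi_\nu/\lambda'$ is $O_*(1)$, uniformly for $\lambda'\gtrsim1$. We write $f\prec g$ if $|f(x)|\le\int g(x+a)\,d\mu(a)$ for a positive measure with $\int\la a\ra^4d\mu\lesssim1$.

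For a function $v$ on $\Sigma$ define the following functions of $x$:
\begin{gather*}
\rho[v]=\rho_0[v]=\int|v|^2dy,\qquad\rho_1[v]=2\,\mathrm{Im}\int\bar v\,\partial_xv\,dy,\\
\rho_2[v]=4\int|\partial_xv|^2dy-\partial_x^2\rho[v],\qquad V[v]=\int|v|^4dy .
\end{gather*}
The bilinear symbol of $\rho_k$ is $(\xi_1+\xi_2)^k$. We omit the argument when $v=u$. Then $\|\rho\|_{L^\infty}\le E^2$ and
\begin{equation}\label{laws}
\partial_t\rho+\partial_x\rho_1=0,\qquad\partial_t\rho_1+\partial_x(\rho_2+V)=0 .
\end{equation}

For functions of $(z,z')$ put $\partial_-=\partial_x-\partial_{x'}$. For functions of $x$ put $\la\Theta,f\otimes g\ra=\iint\Theta(x-x')f(x)g(x')\,dxdx'$. For $\ell\ge1$ we use the weight
$$\chi_\ell=(1+(x-x')^2/\ell^2)^{-1}.$$
Translating $x$ or $x'$ by $a$ changes it by a factor $O(\la a/\ell\ra^2)$. Let $\theta$ be the convolution of $(1+x^2)^{-2}$ with a nonzero, even, nonnegative Schwartz function whose Fourier transform is nonnegative and supported in $[-\frac1{32},\frac1{32}]$. Define $\Theta_\ell(x)=\int_{-\infty}^{x/\ell}\theta$. Then $\Theta_\ell$ is bounded and has frequencies in $[-\frac1{32},\frac1{32}]$. Its derivative $\Theta_\ell'\sim\ell^{-1}\chi_\ell^2$ is even and positive definite.

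In Sections \ref{s3}--\ref{s5} we fix $s\ge1$ and a solution $u\in C(\R;H^\infty)$ with $\|u_0\|_{H^1}\le R$, so that $E\lesssim\|u_0\|_{H^1}$. Implicit constants depend only on $s$ and $R$. We put $I_n=[n\delta,(n+1)\delta]$, where $\delta\le1$ is fixed in Proposition \ref{closure}. Sums in $n$ run over the $I_n$ in a bounded interval $J\ni0$ made of such intervals. No constant depends on $J$. Since $u$ is smooth and $J$ is bounded, all the quantities that we absorb below are finite.

We use the estimate of Takaoka and Tzvetkov \cite{TT}:
\begin{equation}\label{TT}
\|e^{it\Delta}f\|_{L^4([0,1]\times\Sigma)}\lesssim\|f\|_{L^2(\Sigma)} .
\end{equation}

\section{Bilinear estimates}\label{s3}

If $\partial_tf_k+\partial_xF_k=g_k$ for $k=1,2$, then
\begin{equation}\label{divcurl}
\frac d{dt}\la\Theta,f_1\otimes f_2\ra=\la\Theta',F_1\otimes f_2-f_1\otimes F_2\ra+\la\Theta,g_1\otimes f_2+f_1\otimes g_2\ra .
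\end{equation}
For the densities of any function $v$, expanding the square gives
\begin{equation}\label{square}
\begin{split}
&\la\Theta',\rho_2\otimes\rho+\rho\otimes\rho_2-2\rho_1\otimes\rho_1\ra\\
&\qquad=4\iint\Theta'(x-x')|\partial_-(v\otimes v)|^2dzdz'+4\la\Theta',\partial_x\rho\otimes\partial_x\rho\ra .
\end{split}
\end{equation}

\begin{lemma}\label{morawetz}
For each $a\in\R$, the following functions have integral $O(E^4)$ over $(t,x)\in\R^2$:
$$\big\|\partial_-(u\otimes u)|_{x'=x+a}\big\|^2_{L^2(\T^2)},\qquad V(x)\rho(x+a),\qquad\Big|\partial_x\int u(x+a,y)\bar u(x,y)\,dy\Big|^2 .$$
\end{lemma}

\begin{proof}
Differentiate $\la\Theta,\rho_1\otimes\rho-\rho\otimes\rho_1\ra=O(E^4)$ with $\Theta=1_{(-a,\infty)}$, using \eqref{laws}, \eqref{divcurl} and \eqref{square}. For $a=0$ all terms are nonnegative, and this bounds $\partial_x\rho$ in $L^2_{t,x}$. The first two bounds follow for every $a$. The third function is the squared modulus of the trace of an operator of rank at most two on $L^2(\T)$. Its squared Hilbert--Schmidt norm is the first function plus $\partial_x\rho(x)\partial_x\rho(x+a)$.
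\end{proof}

Put $U_K=P_{>K}u\otimes P_{>K}u$ and
\begin{align*}
\cG(t)&=\big\|\partial_-U_0|_{x'=x}\big\|^2_{L^2(\R\times\T^2)}+\|\partial_x\rho\|_{L^2}^2+\la\chi_1^2,V\otimes\rho\ra,\\
\cD_K&=\sup_{\ell\ge1}\frac1\ell\int_J\Big(\|\chi_\ell\partial_-U_K\|_{L^2}^2+\la\chi_\ell^2,V[P_{>K}u]\otimes\rho[P_{>K}u]\ra\Big)dt .
\end{align*}
The lemma gives $\int_\R\cG\,dt+\cD_K\lesssim E^4$. Since $\|f\|_{L^\infty}^3\lesssim\|f\|_{L^1}\|f'\|_{L^2}^2$, and $P_{>K}u$ is an average of translates of $u$, it also gives
\begin{equation}\label{cube}
\int_J\|\rho[P_{>K}u]\|_{L^\infty}^3dt\lesssim E^4\sup_{t\in J}\|P_{>K}u\|_{L^2}^2 .
\end{equation}

We turn to linear estimates on $\Sigma^2$. Let $\mathbf\Delta=\Delta_z+\Delta_{z'}$. For $I=I_n$, with all time integrals over $I$, define
$$\mathcal N=L^1_tL^2+L^{4/3}_{t,z}L^2_{z'}+L^{4/3}_{t,z'}L^2_z,\qquad\|W\|_{\cS(I)}=\|W\|_{L^\infty_tL^2}+\|(i\partial_t+\mathbf\Delta)W\|_{\mathcal N}.$$
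Multipliers $m(\zeta,\zeta')$ may take values in a Hilbert space.

\begin{lemma}\label{linear}
We have $\|W\|_{\cS(I)}\lesssim\min_I\|W(t)\|_{L^2}+\|(i\partial_t+\mathbf\Delta)W\|_{\mathcal N}$. If $|m|\le1$, then
$$\|m(D)W\|_{L^4_{t,z}L^2_{z'}}\lesssim\|W\|_{\cS(I)}.$$
If $m$ is also supported where $|\xi-\xi'|\sim L\gtrsim1$, then
$$\big\|(m(D)W)|_{z'=z}\big\|_{L^2(I\times\Sigma)}\lesssim\|W\|_{\cS(I)} .$$
If moreover $\min\{|\xi|,|\xi'|\}\le2K$ on the support, with $1\le K\le L$, this bound improves by the factor $(K/L)^{1/4}$.
\end{lemma}

\begin{proof}
First let $W$ be a free solution. The $L^4$ bound follows from \eqref{TT} and Minkowski's inequality, because $e^{it\Delta_{z'}}$ is unitary. Its dual gives the first assertion.

For the trace, multiply by a function of $t$ with Fourier support in $[-1,1]$ and apply Cauchy--Schwarz with $\zeta+\zeta'$ fixed. The square of the constant is bounded by the supremum, over $\tau$ and $\zeta+\zeta'$, of the measure of the points $(\alpha,\beta)=(\zeta-\zeta')/2\in\R\times\frac12\Z$ in the support with $|\alpha^2+\beta^2-\tau|\le1$. Here $|\alpha|\sim L$, and $\alpha$ lies in at most two intervals of length $O(K)$; take $K\sim L$ for the unimproved bound. Each $\beta$ contributes $O(1/L)$. Since $\beta^2$ lies in two intervals of length $O(KL)$, there are $O(\sqrt{KL})$ values of $\beta$. The measure is therefore $O(\sqrt{K/L})$.

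For general $W$ use Duhamel's formula and the Christ--Kiselev lemma \cite{CK}: an integral operator bounded from $L^p_t$ to $L^q_t$ of Banach spaces, with $p<q$, remains bounded when restricted to past times. Here $p\le4/3$ and $q\ge2$.
\end{proof}

Write $m'=(\partial_\xi-\partial_{\xi'})m$. We call $m$ \emph{$\ell$-admissible} if $|m|+\ell^{-1}|m'|+\ell^{-2}|m''|\lesssim1$. The identity
\begin{equation}\label{comm}
m(D)\chi_{\ell'}^{-1}=\chi_{\ell'}^{-1}m(D)-2i\ell'^{-2}(x-x')m'(D)-\ell'^{-2}m''(D)
\end{equation}
shows that such multipliers, also operator valued ones, are bounded for the norm $\|\chi_\ell\,\cdot\|_{L^2}$.

Let $\Pi_L=\psi((D_x-D_{x'})/L)$. Our main quantities are
$$Z_{L,K}=\|\chi_{\ell(L)}\Pi_LU_K\|_{L^2(J\times\Sigma^2)},\qquad Y_{L,K}^2=\sum_n\|\chi_{\ell(L)}\Pi_LU_K\|_{\cS(I_n)}^2,$$
and, for $L\ge1/2$, with windows at scale $L$,
$$B_{n,L}[v]=\sum_{L/4\le|j-j'|\lambda\le4L}\ \sup_{h\in\Sigma}\ \la h\ra^{-4}\|v_j\,\tau_hv_{j'}\|^2_{L^2(I_n\times\Sigma)},\qquad B_L=\sum_nB_{n,L}.$$

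\begin{lemma}\label{mult}
If $m$ is $\ell$-admissible and supported in $|\xi-\xi'|\ge L_*$, then
\begin{equation}\label{far}
\Big(\sum_n\|\chi_\ell m(D)U_K\|^2_{L^\infty_tL^2\cap L^4_{t,z}L^2_{z'}(I_n)}\Big)^{1/2}\lesssim\sum_{L'\ge L_*/2}\Big(1+\frac{\ell^2}{\ell(L')^2}\Big)Y_{L',K}.
\end{equation}
For every $K$ we have $B_L[P_{>K}u]\lesssim\sum_{L'\sim L}Y_{L',K}^2$. For $1\le K\le L$,
\begin{equation}\label{B}
B_L[u]\lesssim\sum_{L'\sim L}\big(Y_{L',K}^2+(K/L)^{1/2}Y_{L',0}^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\Pi_{L'}U_K=\chi_{\ell'}^{-1}W$ with $\ell'=\ell(L')$. Then \eqref{comm} and Lemma \ref{linear} give \eqref{far}. For $B_{n,L}$, choose $h=h(j,j')$ and take the $\ell^2$-valued multiplier
$$m=\big(\la h\ra^{-2}\varphi_j(\xi)\varphi_{j'}(\xi')e^{ih\cdot\zeta'}\big)_{j,j'}.$$
On $z'=z$, \eqref{comm} gives $m(D)\Pi_{L'}U_K=(m-\ell'^{-2}m'')(D)W$, and we use the trace estimate. For \eqref{B}, note that the improved trace estimate applies to $U_0-U_K$.
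\end{proof}

The next proposition converts weighted $L^2$ bounds into $\cS$ bounds. Put $w_r(L)=L^{-r}$ for $L\ge1$ and $w_r(L)=L^{-3}$ for $L\le1$. Dividing the symbol of $\Pi_L$ by $\xi-\xi'$, we see that
\begin{equation}\label{ZD}
Z_{L,K}\lesssim\ell(L)^{1/2}L^{-1}\cD_K^{1/2}\lesssim w_{1/2}(L)\cD_K^{1/2}.
\end{equation}

\begin{proposition}\label{closure}
If $\delta=\delta(s,R)$ is small enough, then for all $r\in[\frac12,s]$,
\begin{align}
\sup_L\frac{Y_{L,0}}{w_r(L)}&\lesssim\sup_L\frac{Z_{L,0}}{w_r(L)},\label{cl1}\\
\sup_{L,K}\frac{\la K\ra^rY_{L,K}}{w_{1/2}(L)}&\lesssim\sup_K\la K\ra^r\cD_K^{1/2}+\sup_L\frac{Y_{L,0}}{w_r(L)}.\label{cl2}
\end{align}
\end{proposition}

\begin{proof}
Write $\chi=\chi_{\ell(L)}$ and $\omega=1+\ell(L)^2/\ell(L')^2$. We claim that, with a constant independent of $\delta$,
\begin{equation}\label{rec}
Y_{L,K}\lesssim\delta^{-\frac12}Z_{L,K}+\delta^{\frac12}\sum_{L'\gtrsim L}\omega Y_{L',K/8}+1_{K\ge8}\,\delta^{\frac12}K^{-\frac12}\!\!\sum_{L'\gtrsim\max\{L,K\}}\!\!\omega Y_{L',0}.
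\end{equation}
Apply the first assertion of Lemma \ref{linear} to $\chi\Pi_LU_K$ on each $I_n$. The minimum in time is accounted for by the first term of \eqref{rec}. So is the commutator $[\mathbf\Delta,\chi]\Pi_LU_K$, measured in $L^1_tL^2$, because $L\le\ell(L)$. By symmetry it remains to estimate
$$\chi\Pi_L\sum_jP_{>K}(|u|^2u)\otimes P_{>K}u_j\quad\text{in }L^{4/3}_{t,z}L^2_{z'}.$$

Call $Q_ju$ near and $(1-Q_j)u$ far. Call $P_{\le K/8}u$ low and $P_{>K/8}u$ high. Split each factor of $|u|^2u$ into the four resulting pieces. Products of three near pieces are annihilated by $\Pi_L$, and products of three low pieces by $P_{>K}$. So in the $j$-th term we may replace $|u|^2u$ by a function $f_j$ with
$$|f_j|\lesssim(\cM u)^2|(1-Q_j)P_{>K/8}u|+\cM u\,\cM(P_{>K/8}u)\,|(1-Q_j)P_{\le K/8}u| .$$
We now discard $\Pi_L$ and the projection $P_{>K}$ on the first factor. They are averages of translations at scales $O(\ell(L))$. By \eqref{comm} the windows are almost orthogonal with the weight $\chi$, so for fixed $(t,z)$,
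$$\Big\|\chi\sum_jf_j(z)P_{>K}u_j\Big\|^2_{L^2_{z'}}\lesssim\sum_j|f_j(z)|^2\|\chi P_{>K}u_j\|_{L^2_{z'}}^2 .$$
By H\"older's inequality, the norm to be estimated is bounded by a constant times
$$\|u\|_{L^4}^2\|\chi m_1(D)U_{K/8}\|_{L^4L^2}+\|u\|_{L^4}\|P_{>K/8}u\|_{L^4}\|\chi m_2(D)U_0\|_{L^4L^2}.$$
Here $m_1,m_2$ are $\ell^2$-valued and $\ell(L)$-admissible. The support of $m_1$ lies in $|\xi-\xi'|\gtrsim L$. That of $m_2$ lies in $|\xi-\xi'|\gtrsim\max\{L,K\}$, and $m_2=0$ if $K<8$. The embedding $H^{1/2}\subset L^4$ gives $\|P_{>K}u\|_{L^4(I_n\times\Sigma)}\lesssim\delta^{1/4}\la K\ra^{-1/2}$. Thus \eqref{far} yields \eqref{rec}.

Finally, $\sum_{L'\gtrsim L}\omega\,w_r(L')\lesssim w_r(L)$. For $K\ge1$ we also have
$$K^{-1/2}\sum_{L'\gtrsim\max\{L,K\}}\omega\,w_r(L')\lesssim K^{-r}w_{1/2}(L).$$
Take suprema in \eqref{rec}, use \eqref{ZD}, and absorb the second term by choosing $\delta$ small.
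\end{proof}

\section{Modified densities}\label{s4}

For a symbol $\gamma(\zeta_1,\dots,\zeta_4)$ define the quartic density
$$\Lambda[\gamma](x)=c\sum_{\eta_1-\eta_2+\eta_3-\eta_4=0}\int e^{i\sigma x}\gamma\ \widehat u(\zeta_1)\overline{\widehat u(\zeta_2)}\widehat u(\zeta_3)\overline{\widehat u(\zeta_4)}\,d\xi_1\cdots d\xi_4,$$
with $c$ chosen so that $\Lambda[1]=V$. We use the variables
\begin{align*}
\sigma&=\xi_1-\xi_2+\xi_3-\xi_4,&\bar\xi&=\tfrac14(\xi_1+\xi_2+\xi_3+\xi_4),\\
p&=\tfrac12(\xi_1-\xi_2-\xi_3+\xi_4),&q&=\tfrac12(\xi_1+\xi_2-\xi_3-\xi_4),
\end{align*}
and $\eta_{12}=\eta_1-\eta_2$, $\eta_{14}=\eta_1-\eta_4$. Then
\begin{equation}\label{res}
|\zeta_1|^2-|\zeta_2|^2+|\zeta_3|^2-|\zeta_4|^2=2\bar\xi\sigma+2pq+2\eta_{12}\eta_{14}.
\end{equation}
Put $\vartheta_0=\phi(16\sigma)$ and $\vartheta=\phi(4p)\phi(4q)$. To a symbol $\gamma$ we associate the correction
$$\beta=\gamma\,\vartheta_0\vartheta\,\frac{pq}{pq+\eta_{12}\eta_{14}},$$
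where the fraction is $1$ if $\eta_{12}\eta_{14}=0$. There is no small divisor, since $|pq|\le1/4$ on the support.

Errors will be measured by
$$e_n=\int_{I_n}\cG\,dt+\sum_{L\ge1/2}L^2B_{n,L}[u],\qquad\cE=\sum_ne_n,$$
and, for $N\ge16$, by
$$\cE_N=\sum_{L>N/16}L^2B_L[u]+\sum_{1/2\le L\le N/16}L^2B_L[P_{>N/4}u]+\int_J\la\chi_1^2,V\otimes\rho[P_{>N/4}u]\ra\,dt .$$

\begin{lemma}\label{master}
If $\|\gamma\|<\infty$, then $\Lambda[\beta]\prec\|\gamma\|\rho^2$ and
\begin{equation}\label{nf}
\Lambda[pq\gamma\vartheta_0]=\tfrac i2\partial_t\Lambda[\beta]+i\partial_x\Lambda[\bar\xi\beta]+g,
\end{equation}
where
\begin{equation}\label{gbound}
\|g\|_{L^1(I_n\times\R)}+\|\Lambda[\gamma\vartheta_0(1-\vartheta)]\|_{L^1(I_n\times\R)}\lesssim\|\gamma\|e_n .
\end{equation}
Suppose in addition that $N\ge16$ and that $\gamma$ is supported in $|\bar\xi|\ge N-|p|-|q|$. Then $\|g\|_{L^1(J\times\R)}\lesssim\|\gamma\|\cE_N$, and $\Lambda[\beta]$ is unchanged if $u$ is replaced by $P_{>N/4}u$.
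\end{lemma}

\begin{proof}
\underline{Separated velocities.} We have
$$1-\vartheta=\sum_{L\ge1/2}\big(\psi(p/L)\phi(q/L)+\phi(2p/L)\psi(q/L)\big).$$
Consider the first product; the second is symmetric to it. Multiplied by $pq\gamma\vartheta_0$ it is $O_*(L^2\|\gamma\|)$, and multiplied by $\gamma\vartheta_0$ it is $O_*(\|\gamma\|)$. Split the four factors into windows $j_1,\dots,j_4$ at scale $L$. Only terms with $|j_1-j_3|\lesssim1$ contribute, and then $(j_1,j_2)$ and $(j_3,j_4)$ are pairs occurring in $B_{n,L}$. Expand the symbol into translations and apply Cauchy--Schwarz. This bounds the $L^1$ norms by $L^2\|\gamma\|B_{n,L}[u]$ and $\|\gamma\|B_{n,L}[u]$ respectively.

\underline{Close velocities.} By \eqref{res}, the identity \eqref{nf} holds with $g$ equal to $\Lambda[pq\gamma\vartheta_0(1-\vartheta)]$ plus sextic terms. These are constant multiples of $\Lambda[\beta]$ with one factor $u$ replaced by $|u|^2u$.

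Expand $\gamma$ into translations by $h$. Expand $\beta/\gamma$ by the Fourier transform in $(p,q,\sigma)$, with dual variable $a\in\R^3$. If $\eta_{12}\eta_{14}\ne0$, this transform is $O(\la a\ra^{-20}|\eta_{12}\eta_{14}|^{-1})$. Otherwise it is a fixed Schwartz function, and we write
$$1_{\eta_{12}\eta_{14}=0}=1_{\eta_{12}=0}+1_{\eta_{14}=0}-1_{\eta_{12}=\eta_{14}=0}.$$
So the form is bounded by an average, against $\la a\ra^{-20}da\,d|\mu|(h)$, of
$$\Xi=|(f_1,f_2)(f_3,f_4)|+|(f_1,f_4)(f_3,f_2)|+\sum_{\eta_1-\eta_2+\eta_3-\eta_4=0}\frac{\prod_\nu|\widehat{f_\nu}(\eta_\nu)|}{\la\eta_{12}\ra\la\eta_{14}\ra}.$$
Here $(\cdot,\cdot)$ is the scalar product of $L^2(\T)$, and $f_\nu$ is a $y$-translate of the $\nu$-th factor at a point $x+x_\nu$. Each difference $x_\nu-x_{\nu'}$, $\nu\ne\nu'$, is a nonzero linear form in $a$ plus $O(\la h\ra)$.

With $G(\eta)=\la\eta\ra^{-1}\in\ell^{4/3}$, Young's inequality bounds the last sum by
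$$\|\widehat{f_1}\|_{\ell^\infty}\|\widehat{f_3}\|_{\ell^2}\big\|G*|\widehat{f_2}|\big\|_{\ell^4}\big\|G*|\widehat{f_4}|\big\|_{\ell^4}\lesssim\|f_1\|_{L^1}\|f_2\|_{L^2}\|f_3\|_{L^2}\|f_4\|_{L^2}.$$
Hence
\begin{equation}\label{Xi}
\Xi\lesssim\prod_\nu\|f_\nu\|_{L^2(\T)},
\end{equation}
which gives the bound on $\Lambda[\beta]$. We also obtain
$$\Xi\lesssim\|f_1\|_{L^{4/3}}\|f_3\|_{L^2}\big(\|f_2\|_{L^4}\|f_4\|_{L^2}+\|f_4\|_{L^4}\|f_2\|_{L^2}\big).$$
If $f_1$ is the cubic factor, this yields $\Xi\lesssim\sum_{\nu\ne\nu'}V(x+x_\nu)\rho(x+x_{\nu'})$. The other positions are symmetric. Integrating in $x$, $a$ and $h$ gives $C\|\gamma\|\la\chi_1^2,V\otimes\rho\ra$, and \eqref{gbound} follows.

\underline{Localization.} Under the support assumption, $|p|,|q|\le N/8$ and $|\sigma|\le1/8$ imply $|\xi_\nu|\ge N/2$ for all $\nu$. So we may replace $u$ by $P_{>N/4}u$ in the terms with $L\le N/16$, in $\Lambda[\beta]$, and in the three linear factors of the sextic terms. Since $V[P_{>N/4}u]\prec V$, the same estimates now give $\cE_N$.
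\end{proof}

For a function $m(\xi)$ put
$$\gamma_m=\iint_{[-1/2,1/2]^2}m''(\bar\xi+t_1p+t_2q)\,dt_1dt_2,\qquad\text{so that }\|\gamma_m\|\lesssim\|m''\|.$$
Below, $\pm$ is $+$ for $\nu=1,3$ and $-$ for $\nu=2,4$. Then
\begin{equation}\label{second}
\sum_\nu\pm\, m(\xi_\nu\mp\sigma/4)=pq\,\gamma_m .
\end{equation}
If $m''$ is supported in $|\xi|\ge N$, then $\gamma_m$ satisfies the support assumption of Lemma \ref{master}.

For a bilinear density with symmetric real symbol $m(\xi_1,\xi_2)$, the nonlinearity contributes $\frac i2\Lambda[\sum_\nu\pm\, m(\xi_\nu,\xi_\nu\mp\sigma)]$ to the time derivative. In particular,
\begin{equation}\label{flux}
\frac d{dt}\int m(\xi)|\widehat u|^2(d\zeta)=\frac i2\int\Lambda[pq\gamma_m]\,dx .
\end{equation}
The local version is as follows.

\begin{lemma}\label{local}
Let $v=a(D_x)u$, where $a$ is real, smooth, and constant for large $|\xi|$. For $k=0,1$ put $m_k=(2\xi)^ka^2$, let $\beta_k$ be the correction associated to $\gamma_{m_k}$, and set
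$$R_k(\xi,\sigma)=\frac{m_k(\xi-\sigma/4)-(2\xi-\sigma)^ka(\xi)a(\xi-\sigma)}{2\sigma},\qquad\text{so that }R_k(\xi,0)=\tfrac18m_k'(\xi).$$
Up to functions with no frequencies in $(-\frac1{16},\frac1{16})$,
$$\partial_t(\rho_k[v]+b_k)+\partial_x(\rho_{k+1}[v]+c_k+r_k)=g_k .$$
Here $b_k=\frac14\Lambda[\beta_k]$, $c_k=\frac12\Lambda[\bar\xi\beta_k]$ and $r_k=\Lambda[\vartheta_0\sum_\nu R_k(\xi_\nu,\pm\sigma)]$. The source $g_k$ is $\frac i2$ times the term $g$ of Lemma \ref{master} for $\gamma_{m_k}$.
\end{lemma}

\begin{proof}
By \eqref{second}, the nonlinear contribution is $\frac i2\Lambda[pq\gamma_{m_k}-2\sigma\sum_\nu R_k(\xi_\nu,\pm\sigma)]$. Insert $\vartheta_0$ and use \eqref{nf}.
\end{proof}

The neglected terms vanish when paired with $\Theta_\ell$. We may therefore use these identities in \eqref{divcurl} with $\Theta=\Theta_\ell$.

\section{Frequency localized Morawetz estimates}\label{s5}

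Put
$$A=E+\sup_{t\in J,\ N\ge1}N^s\|P_{>N}u(t)\|_{L^2},\qquad M^2=A^2(E^2+\cE),\qquad Y=\sup_L\frac{Y_{L,0}}{w_s(L)}.$$
We begin with interactions of two high frequencies.

\begin{lemma}\label{hh}
For all $K$ we have $\cD_K\lesssim\la K\ra^{-2s}M^2$.
\end{lemma}

\begin{proof}
Since $\cD_K\lesssim E^4\le M^2$, it suffices to prove, for $N\ge16$, that
\begin{equation}\label{Drec}
\cD_{2N}\lesssim N^{-2s}M^2+N^{-1}\cD_{N/4},
\end{equation}
and then to absorb the last term for large $N$. Put
$$\alpha=1-\phi(\xi/N),\quad a=\alpha^3,\quad v=a(D_x)u,\quad w=\alpha^2(D_x)u,\quad u_*=P_{>N/4}u,$$
and $\mathsf m=A^2N^{-2s}$. Then $\|u_*\|_{L^2}^2\lesssim\mathsf m$ and $\|\partial_xv\|_{L^2}^2\lesssim N^2\mathsf m$. For $s=1$ the second bound follows from $A\ge E$.

Apply Lemma \ref{local}, and write $f_k=\rho_k[v]+b_k$ and $F_k=\rho_{k+1}[v]+c_k+r_k$. Since $\|\gamma_{m_k}\|\lesssim N^{k-2}$,
\begin{equation}\label{sizes}
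\begin{gathered}
b_k\prec N^{k-2}\rho[u_*]^2,\qquad c_k\prec N^{k-1}\rho[u_*]^2,\qquad\vartheta_0R_k=O_*(N^{k-1}),\\
\|f_k\|_{L^1}\lesssim N^k\mathsf m,\qquad\|g_k\|_{L^1(J\times\R)}\lesssim N^{k-2}\cE .
\end{gathered}
\end{equation}
Also $\|f_1\|_{L^1}\lesssim E^2$. Let $\Theta=\Theta_\ell$ with any $\ell\ge1$. Applying \eqref{divcurl} to $\la\Theta,f_1\otimes f_0-f_0\otimes f_1\ra$, we get
\begin{equation}\label{mor}
\Big|\int_J\la\Theta',F_1\otimes f_0-F_0\otimes f_1\ra\,dt\Big|\lesssim\mathsf m(E^2+\cE)=N^{-2s}M^2 .
\end{equation}
By \eqref{square}, the quartic part of the integrand is at least $2\iint\Theta'|\partial_-(v\otimes v)|^2$. We will show that the remaining terms equal $\la\Theta',V[w]\otimes\rho[w]\ra$, up to errors whose time integrals are bounded by the right side of \eqref{Drec}. This proves \eqref{Drec}, because $P_{>2N}u=P_{>2N}v=P_{>2N}w$.

\underline{Reductions.} We may insert $\vartheta_0$ in the symbol of $V[w]$. Next insert $\vartheta$ in the symbols of $r_0$, $r_1$ and $V[w]$. By \eqref{gbound} and \eqref{sizes}, the error is $O(\mathsf m\cE)$. After this step every factor $u$ can be replaced by $u_*$, and $r_k\prec N^{k-1}V[u_*]$. The octic terms $(c_1+r_1)\otimes b_0$ and $(c_0+r_0)\otimes b_1$ then contribute $O(N^{-2}\cD_{N/4})$.

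\underline{The sextic symbols.} As $\Theta'$ is even, we may place the quartic density at $x$ and the quadratic one at $x'$. Let $\xi_5,\xi_6$ be the frequencies of $u,\bar u$ at $x'$, and let $\xi'=(\xi_5+\xi_6)/2$. The integration forces $\xi_6-\xi_5=\sigma$. Hence $\xi_1,\dots,\xi_4$ differ from $\bar\xi$, and $\xi_5,\xi_6$ from $\xi'$, by linear forms in $p,q,\sigma$. In the presence of $\vartheta_0\vartheta$ these forms are $O_*(1)$. We use repeatedly that $f'=O_*(1/N)$ implies $f(\xi)-f(\tilde\xi)=(\xi-\tilde\xi)O_*(1/N)$.

The terms containing $r_k$, minus $V[w]\otimes\rho[w]$, have symbol $\vartheta_0\vartheta$ times
$$\sum_{\nu=1}^4(R_1-2\xi'R_0)(\xi_\nu,\pm\sigma)\,a(\xi_5)a(\xi_6)-\prod_{\nu=1}^6\alpha^2(\xi_\nu).$$
Since $R_1(\xi,0)-2\xi R_0(\xi,0)=a(\xi)^2/4$, this equals
$$\alpha^6(\bar\xi)\alpha^6(\xi')-\alpha^8(\bar\xi)\alpha^4(\xi')+O_*(1/N)+(\bar\xi-\xi')O_*(1/N).$$
The first two terms together are also $(\bar\xi-\xi')O_*(1/N)$.

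The terms containing $b_k$ and $c_k$ have symbol
$$\tfrac12(\bar\xi-\xi')(\beta_1-2\xi'\beta_0)\,a(\xi_5)a(\xi_6).$$
Writing $\xi'=\bar\xi-(\bar\xi-\xi')$, this is the correction $\beta$ associated to a symbol of the form $(\bar\xi-\xi')O_*(1/N)+(\bar\xi-\xi')^2O_*(N^{-2})$.

We are thus left with symbols of three types:
$$O_*(1/N),\qquad(\xi_1-\xi_5)O_*(1/N),\qquad(\xi_1-\xi_5)(\xi_2-\xi_6)O_*(N^{-2}).$$

\underline{The sextic errors.} Expand into translations. In $y$, use H\"older's inequality for the terms coming from $r_k$, and \eqref{Xi} for those coming from $\beta_k$. The first type contributes $O(N^{-1}\cD_{N/4})$. Each factor $\xi_1-\xi_5$ or $\xi_2-\xi_6$ produces a translate of $\partial_-U_{N/4}$ or of its conjugate. The third type occurs only with $\beta_k$, so it contributes $O(N^{-2}\|\rho[u_*]\|_{L^\infty}\cD_{N/4})$. By Cauchy--Schwarz, the second type contributes at most a constant times
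$$N^{-1}\cD_{N/4}^{1/2}\Big(\int_J\big\la\Theta',\|u_*\|_{L^6_y}^6\otimes\rho[u_*]\big\ra\,dt\Big)^{1/2}.$$
Now $\|f\|_{L^6(\T)}^6\lesssim\|f\|_{L^2}^4\|f\|_{H^1}^2$. By \eqref{cube}, the last integral is $\lesssim E^2\int_J\|\rho[u_*]\|_{L^\infty}^3dt\lesssim E^2\mathsf m$. This completes the proof of \eqref{Drec}.
\end{proof}

Next we treat a high frequency interacting with a low one.

\begin{lemma}\label{hl}
For $L\ge16/c_0$,
$$Z_{L,0}^2\lesssim L^{-2s}M^2+L^{-2}\cE_{L/8}+L^{-2-2s}Y^2 .$$
\end{lemma}

\begin{proof}
Write $\chi=\chi_{\ell(L)}$ and $\Theta=\Theta_{\ell(L)}$. By \eqref{ZD} and Lemma \ref{hh}, $Z_{L,\lambda}\lesssim L^{-s}M$. Considering $U_0-U_\lambda$, it therefore suffices to bound $\|\chi W\|^2_{L^2(J\times\Sigma^2)}$ for the finitely many functions
$$W=u_j\otimes u_{j'},\qquad L/4\le|j|\lambda\le4L,\quad|j'|\le3 .$$

Apply Lemma \ref{local} with $k=0$ to $u_j$ and $u_{j'}$, and insert the two identities in \eqref{divcurl}. The two densities have $L^1$ norms $O(A^2L^{-2s})$ and $O(E^2)$. The two sources have $L^1$ norms $O(L^{-2}\cE_{L/8})$ and $O(L^{-2}\cE)$. So the boundary and source terms are $O(L^{-2s}M^2+L^{-2}\cE_{L/8})$.

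The quartic part of the $\Theta'$ term is $2\,\mathrm{Im}\iint\Theta'\,\overline W\partial_-W$. By \eqref{comm},
$$\|\chi(\partial_--i(j-j')\lambda)W\|_{L^2}\le Cc_0L\|\chi W\|_{L^2}$$
with an absolute constant $C$. Since $|j-j'|\lambda\ge L/8$ and $c_0$ is small, the quartic part has a fixed sign and modulus $\gtrsim\|\chi W\|_{L^2}^2$.

It remains to bound the corrections. Let $u_j^*=\phi((D_x-j\lambda)/2\lambda)u$. For the window $j$, the four functions $\rho[u_j]$, $L^{-1}\rho_1[u_j]$, $L^2b_0$ and $Lc_0$ of Lemma \ref{local} are all $\prec\rho[u_j^*]$, and likewise for $j'$. Hence the terms that contain a density $b_0$ or $c_0$, but no $r_0$, contribute
$$\lesssim L^{-2}\|\chi\,u_j^*\otimes u_{j'}^*\|^2_{L^2(J\times\Sigma^2)}\lesssim L^{-2-2s}Y^2,$$
by \eqref{far}.

The term $r_0$ for the window $j$ is an average, of total mass $O(1/L)$, of translates of $\int\tau_hu_j^*\,\overline{|u|^2u}\,dy$ and of its conjugate. It contains only frequencies $|\sigma|\le1/8$. So we may replace $|u|^2u$ by $|u|^2u-|Q_{j'}u|^2Q_{j'}u$, which is $O((\cM u)^2|(1-Q_{j'})u|)$. The contribution of this term on $I_n$ is therefore bounded by an average of
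$$L^{-2}\|u\|_{L^4}^2\,\|\chi\,\tau_hu_j^*\otimes u_{j'}^*\|_{L^4L^2}\,\|\chi\,(1-Q_{j'})u\otimes u_{j'}^*\|_{L^4L^2}.$$
By \eqref{far}, the sum in $n$ is $O(L^{-2-2s}Y^2)$. The term $r_0$ for the window $j'$ is treated by exchanging $j$ and $j'$.
\end{proof}

We can now close the estimates.

\begin{proposition}\label{main}
Let $\varepsilon=1/(8s)$. Then $\cE\lesssim E^4$, and $\cE_N\lesssim N^{2-2s-\varepsilon}A^2$ for $N\ge16$.
\end{proposition}

\begin{proof}
Put $X=Y+M$. By \eqref{cl2} and Lemma \ref{hh},
$$Y_{L,K}\lesssim\la K\ra^{-s}w_{1/2}(L)X .$$
Use \eqref{B} with $K\sim L^{1-1/(4s)}$. This gives, for $L\ge1$,
\begin{equation}\label{gain}
B_L[u]\lesssim\big(L^{-2s-1/2}+L^{-2s-\varepsilon}\big)X^2\lesssim L^{-2s-\varepsilon}X^2 .
\end{equation}
So the first sum in $\cE_N$ is $O(N^{2-2s-\varepsilon}X^2)$. By Lemma \ref{mult}, the second sum is $\lesssim\sum_{L\le N}L^2N^{-2s}L^{-1}X^2\lesssim N^{1-2s}X^2$.

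In the last term of $\cE_N$, use $V\lesssim V[P_{>N/32}u]+V[P_{\le N/32}u]$. The first part contributes $O(\cD_{N/32})$. Since $\chi_1\le\chi_N$, the second contributes
$$\lesssim\sum_n\|u\|_{L^4(I_n\times\Sigma)}^2\|\chi_NP_{\le N/32}u\otimes P_{>N/4}u\|_{L^4L^2(I_n)}^2\lesssim N^{-2s}Y^2$$
by \eqref{far}. Altogether,
\begin{equation}\label{EN}
\cE_N\lesssim N^{2-2s-\varepsilon}X^2 .
\end{equation}

Lemma \ref{hl} now gives $Z_{L,0}^2\lesssim L^{-2s}(M^2+L^{-\varepsilon}X^2)$ for large $L$. For all $L$, \eqref{ZD} gives $Z_{L,0}\lesssim w_{1/2}(L)E^2$. Splitting at $L=L_1$ in \eqref{cl1}, we obtain
$$Y\le C(L_1)M+CL_1^{-\varepsilon/2}(Y+M).$$
Taking $L_1$ large, we conclude that $X\lesssim M$.

Everything so far also holds with $s$ replaced by $1$, with the same $\delta$ and hence the same $\cE$. In that case $A\lesssim E$. Moreover, \eqref{cl1} with $r=1/2$, \eqref{ZD} and Lemma \ref{mult} give $B_L[u]\lesssim E^4$ for all $L\ge1/2$. Using this for $L\le L_2$ and \eqref{gain} for $L>L_2$, we find
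$$\cE\le C(L_2)E^4+CL_2^{-1/8}E^2(E^2+\cE).$$
For $L_2$ large this gives $\cE\lesssim E^4$. Returning to the given $s$, we have $X\lesssim M\lesssim A$, and \eqref{EN} finishes the proof.
\end{proof}

\section{Proof of the main results}\label{s6}

\begin{proof}[Proof of Theorem \ref{thm2}]
First let $u$ be smooth. For $N\ge16$ take $m=(1-\phi(\xi/N))^2$, so that $\|\gamma_m\|\lesssim N^{-2}$. Integrate \eqref{nf} in $t$ and $x$ and use \eqref{flux}. The boundary terms are $O(N^{-2}\|P_{>N/4}u\|_{L^2}^2)$, and the remaining term is $O(N^{-2}\cE_N)$. By Proposition \ref{main},
\begin{equation}\label{tail}
\sup_{t\in J}\|P_{>N}u(t)\|_{L^2}^2\le\|P_{>N}u_0\|_{L^2}^2+CN^{-2s-\varepsilon}A^2 .
\end{equation}
Use \eqref{tail} for large $N$ and conservation of mass for the other $N$. This gives $A\lesssim\|\la\partial_x\ra^su_0\|_{L^2}+E$. Now multiply \eqref{tail} by $N^{2s}$, sum in $N$, and let $J$ increase to $\R$. General data are treated by approximation, continuity of the flow in $H^1$, and lower semicontinuity of the norm.
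\end{proof}

For the periodic direction we use a conservation law of the one dimensional equation. For $\kappa\ge1$ let $T_\kappa=(2\kappa+\partial_y)^{-1}$ on $\T$, that is,
$$T_\kappa f(y)=\int_0^\infty e^{-2\kappa h}f(y-h)\,dh .$$
Its norms from $L^2$ to $L^2$ and to $L^\infty$ are $O(\kappa^{-1})$ and $O(\kappa^{-1/2})$. If $\|f\|_{L^2}^2\le c\kappa$ with $c$ small, the equation
$$\Gamma=T_\kappa(\bar f-\tfrac12f\Gamma^2)$$
therefore has a unique solution with $\|\Gamma\|_{L^\infty}\lesssim\kappa^{-1/2}\|f\|_{L^2}$, and this solution satisfies $\|\Gamma\|_{L^2}\lesssim\kappa^{-1}\|f\|_{L^2}$. Put $\Phi_\kappa(f)=\int_\T f\Gamma\,dy$.

\begin{lemma}\label{zs}
The functional $\Phi_\kappa$ is conserved by smooth solutions of $i\partial_tf+\partial_y^2f=|f|^2f$ on $\T$. With $\widehat f$ the unitary Fourier coefficients,
$$8\kappa^3\Phi_\kappa(f)=\sum_\eta\frac{8\kappa^3}{2\kappa-i\eta}|\widehat f(\eta)|^2-4\kappa^3\int fT_\kappa\big(f(T_\kappa\bar f)^2\big)dy+\cR(f).$$
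The remainder is invariant under $f\mapsto e^{i\theta}f$. Uniformly in $\kappa$, for $\|f\|_{L^2}^2\le c\kappa/4$, it satisfies $|\cR(f)|\lesssim\|f\|_{L^2}^6$ and $\|D^2\cR(f)\|\lesssim\|f\|_{L^2}^4$, where $D$ is the real derivative on $L^2(\T)$.
\end{lemma}

\begin{proof}
The vector $\Psi=\exp(\kappa y+\frac12\int_0^yf\Gamma)\,(1,\Gamma/\sqrt2)^{\mathsf T}$ solves the Zakharov--Shabat system
$$\partial_y\Psi=\begin{pmatrix}\kappa&f/\sqrt2\\ \bar f/\sqrt2&-\kappa\end{pmatrix}\Psi .$$
Hence the trace of its monodromy matrix is $2\cosh(2\pi\kappa+\Phi_\kappa/2)$. This trace is conserved by the defocusing cubic NLS on $\T$, see \cite{GK}. By continuity in time, so is $\Phi_\kappa$.

Regard $f$ and $\bar f$ as independent variables. Then $\Phi_\kappa$ is analytic and $O(1)$ on a ball of radius $\sqrt{c\kappa}$, and it is invariant under phase rotation. Iterating the equation for $\Gamma$ gives the terms of degree two and four. Cauchy's estimates bound the term of degree $2k$ by $C(\|f\|_{L^2}^2/c\kappa)^k$, and bound its derivatives accordingly. Sum over $k\ge3$.
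\end{proof}

\begin{proposition}\label{incr}
Let $\|u_0\|_{H^1}\le R$. There are $\kappa_0=\kappa_0(R)$ and a function $\Omega(T)$ decreasing to $0$, with $\Omega(0)\lesssim\|u_0\|_{H^1}^4$, such that
$$|F(t_2)-F(t_1)|\lesssim\Omega(T)\qquad\text{for all }t_1,t_2\ge T\ge0 .$$
This holds uniformly for the functions
$$F(t)=\int m(\xi)|\widehat u|^2(d\zeta),\ \ \|m''\|\le1,\qquad\text{and}\qquad F(t)=\int\frac{8\kappa^3}{2\kappa-i\eta}|\widehat u|^2(d\zeta),\ \ \kappa\ge\kappa_0 .$$
Moreover $\|u(t)\|_{L^4}\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Take $s=1$ and suppose first that $u$ is smooth. By Proposition \ref{main}, $\sum_{n\in\Z}e_n\lesssim E^4$. We claim that
\begin{equation}\label{inc}
|F(t_2)-F(t_1)|\lesssim\sum_{I_n\cap[t_1,t_2]\ne\emptyset}e_n+E^2\big(\|\rho(t_1)\|_{L^\infty}+\|\rho(t_2)\|_{L^\infty}\big).
\end{equation}
By Lemma \ref{master}, the right side bounds $|\int_{t_1}^{t_2}\int\Lambda[pq\gamma]\,dxdt|$ whenever $\gamma=O_*(1)$. In view of \eqref{flux}, this proves \eqref{inc} for the first family.

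For the second family, choose $\kappa_0\ge1$ so that $E^2\le c\kappa_0/4$. Lemma \ref{zs} gives
$$8\kappa^3\int\Phi_\kappa(u(t,x,\cdot))\,dx=F(t)+\int\Lambda[\gamma_\kappa]\,dx+\int\cR(u)\,dx .$$
Here $\gamma_\kappa$ is an average of $y$-translations with $\|\gamma_\kappa\|\le4\kappa^3(2\kappa)^{-3}=1/2$. The inequality $\|f\|_{L^4(\T)}^4\lesssim\|f\|_{L^2}^3\|f\|_{H^1}$ yields
\begin{equation}\label{L4}
\|u\|_{L^4}^4\lesssim E^2\|\rho\|_{L^\infty}.
\end{equation}
So the last two integrals are $O(E^2\|\rho\|_{L^\infty})$.

Write $\partial_tu=i\partial_x^2u+i(\partial_y^2u-|u|^2u)$. By Lemma \ref{zs}, the second summand does not change $\Phi_\kappa$. The first does not change the quadratic term. Therefore
$$\frac d{dt}\,8\kappa^3\int\Phi_\kappa(u)\,dx=-2i\int\Lambda[pq\gamma_\kappa]\,dx-\int D^2\cR(u)[\partial_xu,i\partial_xu]\,dx .$$
The first term has already been estimated.

In the second term, at points with $\rho(x)>0$, write $\partial_xu=i\theta u+r$ with $\theta=\rho_1/2\rho$. With norms in $L^2(\T)$ and $L^2(\T^2)$, we have $\|\theta u\|+\|r\|\lesssim\|\partial_xu\|$ and
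$$\rho\|r\|^2=\tfrac12\big\|\partial_-U_0|_{x'=x}\big\|^2+\tfrac14|\partial_x\rho|^2 .$$
Phase invariance gives $D\cR(tu)[iu]=0$ for real $t$ near $1$, and hence $D^2\cR(u)[iu,u]=0$. Thus every remaining term contains a factor $r$, and
$$\int|D^2\cR(u)[\partial_xu,i\partial_xu]|\,dx\lesssim\int\rho^2\|r\|\,\|\partial_xu\|\,dx\lesssim E\|\rho\|_{L^\infty}^{3/2}\cG^{1/2}\lesssim\cG .$$
In the last step we used $\|\rho\|_{L^\infty}^3\lesssim E^2\cG$. This proves \eqref{inc}.

For $u_0\in H^1$, take smooth data converging to $u_0$ in $H^1$. Pass to a subsequence along which each $e_n$ converges, and call the limit $e_n$. By Fatou's lemma, $\sum e_n\lesssim E^4$ and $\int\|\rho\|_{L^\infty}^3dt<\infty$, and \eqref{inc} passes to the limit. The solution is Lipschitz in $H^{-1}$ and bounded in $H^1$, so $\|\rho(t)\|_{L^\infty}$ is uniformly continuous. Hence it tends to $0$, and so does $\|u(t)\|_{L^4}$ by \eqref{L4}. We may take
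$$\Omega(T)=\sum_{(n+1)\delta\ge T}e_n+E^2\sup_{t\ge T}\|\rho(t)\|_{L^\infty}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By time reversal we may assume $t\ge0$. Put
$$m_\kappa(\xi)=\frac{\xi^4}{4\kappa^2+\xi^2},\qquad\mathcal T_\kappa(t)=\int\big(m_\kappa(\xi)+m_\kappa(\eta)\big)|\widehat u(t)|^2(d\zeta).$$
We have $\|m_\kappa''\|\lesssim1$ for $\kappa\ge1$, so Proposition \ref{incr} applies to the weight $m_\kappa(\xi)$. Next,
$$4\kappa^2-\mathrm{Re}\,\frac{8\kappa^3}{2\kappa-i\eta}=\frac{4\kappa^2\eta^2}{4\kappa^2+\eta^2}=\eta^2-m_\kappa(\eta).$$
By conservation of mass, the conclusion of the proposition holds for this weight, uniformly in $\kappa\ge\kappa_0$. Letting $\kappa\to\infty$, it holds for $\eta^2$, and hence for $m_\kappa(\eta)$. Consequently
$$\sup_{t\ge0}\mathcal T_\kappa(t)\le\sup_{0\le t\le T}\mathcal T_\kappa(t)+C\Omega(T)\qquad(\kappa\ge\kappa_0,\ T\ge0).$$
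Note that $m_\kappa(\xi)+m_\kappa(\eta)\sim|\zeta|^2\min\{1,|\zeta|^2/\kappa^2\}$. Taking $T=0$ and $\kappa=\max\{N,\kappa_0\}$ gives \eqref{small}. For fixed $T$ the set $u([0,T])$ is compact in $H^1$, so the first term on the right tends to $0$ as $\kappa\to\infty$. Letting $T\to\infty$ afterwards gives \eqref{tight}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) For $m\in C_c^\infty$ the limit exists by Proposition \ref{incr}, and \eqref{tight} extends this to continuous $m=O(\la\xi\ra^2)$. By \eqref{tight}, the sequences of masses form a precompact set in $\ell^1(\Z;\la\eta\ra^2)$. By Proposition \ref{incr}, all limit points $(I_\eta)$ give the same function $\sum_\eta I_\eta/(2\kappa-i\eta)$ for $\kappa\ge\kappa_0$. Analytic continuation and taking residues show that they coincide.

(ii) For $s>1$ we have $\int(\la\xi\ra^{2s}+\eta^2)^{-1}(d\zeta)<\infty$. By Theorem \ref{thm2} and Cauchy--Schwarz, $\widehat u(t)$ is bounded in $L^1(d\zeta)$, with tails that are small uniformly in $t$. The low frequencies tend to $0$ in $L^\infty$ by Bernstein's inequality, because $\|u(t)\|_{L^4}\to0$.
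\end{proof}

\end{document}
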